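\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\A}{\mathbf{A}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Fpbar}{\overline{\mathbf{F}}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gr}{\mathfrak{r}}
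\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}

\title[Finite test sets for twists]{Finite test sets for twisted central values and Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a number field, and let $p\ge5$ split completely in~$F$. We show that one finite set of quadratic twists suffices to recognise, from central $L$-values, every cohomological cusp form on $\PGL_2/F$ of given level away from~$p$ which has a quadratic twist of root number~$+1$, whatever its weight and its level at~$p$. In weight two, over a totally real field of odd degree, one finite set also supplies every form with a twist of analytic rank one. In particular, all simple factors of all the Jacobians $J_0(Np^n)$, $n\ge0$, have positive rank over a single number field.
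\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\refstepcounter{subsection}
Let $F$ be a number field with ring of adeles~$\A$, let $\gn$ be a non-zero ideal of~$\cO_F$, and let $p\ge5$ be a prime which splits completely in~$F$. Call a cuspidal automorphic representation of $\PGL_2(\A)$ \emph{cohomological} if it contributes to cohomology with coefficients in some irreducible algebraic representation of $\operatorname{Res}_{F/\Q}\PGL_2$, its weight. We write $\Pi(\gn)$ for the set of cohomological representations whose conductor divides $\gn p^n$ for some~$n$. For $F=\Q$ these correspond to newforms with trivial character, of any even weight and any level at~$p$.

By theorems of Luo--Ramakrishnan~\cite{LR} and Li~\cite{Li}, a representation~$\pi$ is determined by the values $L(\half,\pi\otimes\chi)$, as $\chi$ runs over the quadratic characters, provided these are not all zero. Friedberg and Hoffstein~\cite{FH} showed that among the twists there are some of analytic rank zero, and some of analytic rank one, when root numbers permit. We study how many twists these statements require. Analytic methods give a number which grows like a power of the analytic conductor of~$\pi$; see~\cite{Mun} for determination and~\cite{HK} for non-vanishing. On $\Pi(\gn)$ it turns out not to grow at all.

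\begin{thm}[Theorem~\ref{thm:main}]\label{thm:intro-main}
Let $m,r\ge1$, and let $\cX$ be any set of Hecke characters~$\chi$ of~$F$ with $\chi^m=1$. There is a finite subset $\cX_0\subset\cX$ such that, for all $\pi_1,\dots,\pi_r\in\Pi(\gn)$ and $\kappa_1,\dots,\kappa_r\in\CC$, the relation
\[
 \sum_{i=1}^r\kappa_i\,L(\half,\pi_i\otimes\chi)=0
\]
holds for every $\chi\in\cX$ as soon as it holds for every $\chi\in\cX_0$.
\end{thm}

\begin{cor}\label{cor:determination}
There is a finite set $\cX_0$ of quadratic characters with the following property. Let $\pi,\pi'\in\Pi(\gn)$, and suppose that some quadratic twist of~$\pi$ has root number~$+1$. If there is a constant~$\kappa$ such that $L(\half,\pi\otimes\chi)=\kappa L(\half,\pi'\otimes\chi)$ for all $\chi\in\cX_0$, then $\pi\cong\pi'$.
\end{cor}

The condition on root numbers always holds if $F$ has a real place. Our second theorem concerns central derivatives. In it, $A_\pi$ is the simple abelian variety over~$F$ attached to~$\pi$.

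\begin{thm}[Theorem~\ref{thm:rank-one}]\label{thm:intro-rank-one}
Suppose that $F$ is totally real of odd degree. There is a finite set of pairs $(\chi_1,\chi_2)$ of quadratic characters such that every $\pi\in\Pi(\gn)$ of parallel weight two satisfies the following for at least one pair: the function $L(s,\pi\otimes\chi_1)L(s,\pi\otimes\chi_2)$ has a simple zero at $s=\half$, and $A_\pi$ has a point of infinite order over the field cut out by $\chi_1$ and~$\chi_2$.
\end{thm}

\begin{cor}\label{cor:jacobians}
Let $N,r\ge1$, and let $p\ge5$ be prime. There is a multiquadratic number field~$H$ such that $\rank A(H)\ge r\dim A$ for every $n\ge0$ and every quotient $A/\Q$ of $J_0(Np^n)$.
\end{cor}

Both theorems come from one finiteness statement. A twisted central value is the integral of a cohomology class over a modular symbol. As in Emerton's work~\cite{Eme06}, we pass to infinite level at~$p$, where cohomology with constant torsion coefficients accounts for every weight. The modular symbol of~$\chi$ becomes a linear form~$e_\chi$, independent of~$\pi$, which is invariant under a finite index subgroup of the diagonal torus of $\PGL_2(F\otimes\Qp)$. A Heegner divisor gives a linear form of the same kind, on the \'etale cohomology of a Shimura curve over~$\Qp$.

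We prove that all such forms lie in a finitely generated module over a power series ring~$R$ (Theorem~\ref{thm:periods}). The ring comes from Pa\v{s}k\=unas's description of the centre of the category of locally finite representations of $\PGL_2(\Qp)$~\cite{Pas}. By Nakayama's lemma, finite generation can be checked modulo the maximal ideal of~$R$. There it becomes a statement about irreducible mod~$p$ representations, which we verify on the tree (Proposition~\ref{prop:irreducible}). Since $R$ is Noetherian, finitely many of the~$e_\chi$ then generate the rest. Since $R$ commutes with the Hecke operators, the resulting relations can be specialised to each~$\pi$.

\begin{remark}
The case $r=1$ of Theorem~\ref{thm:intro-main} bounds the first non-vanishing twist. For $F=\Q$, Hoffstein and Kontorovich~\cite{HK} conjecture a bound by an arbitrarily small power of the analytic conductor, and this follows on $\Pi(\gn)$. For classical eigenforms of level one, Xue~\cite{Xue} gives explicit discriminants whose twists do not vanish in any admissible weight, by arguments modulo~$2$. The determination of classical eigenforms by fixed quadratic twists is also the subject of the recent preprint~\cite{ZCP}. We claim no novelty in the cases covered by these papers. Our concern is with arbitrary number fields, with uniformity in the level at~$p$, and with derivatives.
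\end{remark}

\begin{remark}
The use of Pa\v{s}k\=unas's centre to prove finiteness theorems for completed cohomology is due to Pan and Pa\v{s}k\=unas; see~\cite{Pan,PT}. Over~$\Q$, $L$-values have been interpolated over universal deformation spaces by Nakamura~\cite{Nak} and Colmez--Wang~\cite{CW}, through Kato's zeta elements. Our proof of Theorem~\ref{thm:intro-main} uses no global Galois representations, which is why it applies to every~$F$. Invariants of supersingular representations under congruence subgroups, which are closely related to Proposition~\ref{prop:irreducible}, were computed by Morra~\cite{Mor}.
\end{remark}

\begin{remark}
Our finite sets are obtained from the ascending chain condition, and we have no bound for their size. We say nothing about Maass forms, or about levels which grow away from~$p$. The hypotheses on~$p$ are those under which we can apply~\cite{Pas}. They are no restriction when the level is fixed and only the weight varies.
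\end{remark}

\section{Smooth representations}
\subsection{Definitions}\label{sec:definitions}
Let $E/\Qp$ be a finite extension, with ring of integers~$\cO$, uniformizer~$\varpi$ and residue field~$k$. We will enlarge~$E$ when convenient. Put $M^\vee=\Hom_\cO(M,E/\cO)$. Let $d=[F:\Q]$, let $G_0=\PGL_2(\Qp)$, and let $G=\prod_{v|p}\PGL_2(F_v)=G_0^d$. We write $\Sm(G)$ for the category of smooth representations of~$G$ on torsion $\cO$-modules, and $\Sm_k(G)$ for the subcategory of objects killed by~$\varpi$.

Let $K\subset G$ be an open pro-$p$ subgroup. An object~$M$ is \emph{admissible} if $M^K[\varpi]$ is finite, or equivalently if $M^\vee$ is finitely generated over the Noetherian ring $\cO[[K]]$. Admissibility passes to subquotients and extensions, and implies that each $H^i(K,M)$ is a cofinitely generated $\cO$-module.

\begin{defn}
An \emph{admissible complex} is a bounded below complex in $\Sm(G)$ whose cohomology groups are admissible and almost all zero.
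\end{defn}

\begin{lem}\label{lem:admissible}
Let $C$ be a bounded below complex in $\Sm(G)$ with $H^i(C)=0$ for $i\gg0$. If every $H^i(K,C)$ is cofinitely generated over~$\cO$, then $C$ is admissible.
\end{lem}
\begin{proof}
Suppose that $H^j(C)$ is admissible for $j<i$. The spectral sequence $H^a(K,H^b(C))\Rightarrow H^{a+b}(K,C)$ then shows that $H^i(C)^K$ is cofinitely generated.
\end{proof}

Write $a(y)=\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$ and $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$. Fix $m\ge1$. For $v|p$, let $\gamma_v$ and~$t_v$ be the elements $a(1+p)^m$ and $a(p)^m$ of the factor of~$G$ indexed by~$v$. Set
\[
 \Delta_0=\langle\gamma_v\rangle_{v|p}\cong\Z^d,\qquad
 \Delta=\langle\gamma_v,t_v\rangle_{v|p}\cong\Z^{2d},
\]
and let $\Gamma\cong\Zp^d$ be the closure of~$\Delta_0$. We regard $\Delta_0$ and~$\Delta$ as discrete groups, so that their cohomology is computed by Koszul complexes. For a bounded below complex~$C$ of smooth torsion $\Gamma$-modules we have $H^i(\Gamma,C)=H^i(\Delta_0,C)$.

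\subsection{Representations of \texorpdfstring{$\PGL_2(\Qp)$}{PGL2(Qp)}}\label{sec:recollections}
We recall the results of Barthel--Livn\'e~\cite{BL} and Breuil~\cite{Bre}, working over~$\Fpbar$. Identify the vertices of the tree of~$G_0$ with the balls in~$\Qp$, so that $a(y)$ acts as multiplication by~$y$. An irreducible representation~$\sigma$ of $\PGL_2(\Zp)$ is a twist of $\Sym^h$ with $h\le p-1$. Its compact induction is a sum $\cInd\sigma=\bigoplus_x\sigma_x$ over the vertices, and has an endomorphism~$T$ which is a sum of rank one maps $\sigma_x\to\sigma_y$ between neighbours.

View $\sigma_x$ as the space of binary forms of degree~$h$. Then the $p+1$ maps leaving~$\sigma_x$ are given by evaluation at the points of $\mathbf{P}^1(\Fp)$. The images of the $p+1$ maps entering~$\sigma_x$ are spanned by the $h$th powers of the $p+1$ pairwise non-proportional linear forms over~$\Fp$. Thus any $p$ of the former maps are jointly injective, and any $p$ of the latter are jointly surjective.

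For $\lambda\in\Fpbar$ the map $T-\lambda$ is injective; call its cokernel $\tau(\sigma,\lambda)$. Every irreducible smooth representation of~$G_0$ is a character, or some $\tau(\sigma,\lambda)$, or a constituent of some $\tau(\sigma,\lambda)$ of length two whose other constituent is a character.

\begin{lem}\label{lem:colimits}
If $\tau\in\Sm_k(G_0)$ is absolutely irreducible, then the functors $\Ext^i_{\Sm_k(G_0)}(\tau,-)$ commute with filtered colimits.
\end{lem}
\begin{proof}
We may enlarge~$k$. The property holds for compact inductions of finite-dimensional representations of compact open subgroups, by Frobenius reciprocity. If it holds for two terms of a short exact sequence, it holds for the third. So it holds for the $\tau(\sigma,\lambda)$, and for characters, which are resolved by the chain complex of the tree. It therefore holds for~$\tau$.
\end{proof}

Let $\cL\subset\Sm(G_0)$ be the category of representations which are unions of subrepresentations of finite length. It contains the admissible representations \cite[Thm.~2.3.8]{Eme10}. For the following results see \cite[\S\S1.1--1.2, Thm.~1.5, Cor.~5.18]{Pas}, and also \cite[Thm.~1.1]{PT}. The centre of a category is the ring of endomorphisms of its identity functor.

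\begin{thm}[Pa\v{s}k\=unas]\label{thm:paskunas}\leavevmode
\begin{enumerate}
\item The category $\cL$ is the product of its blocks. A block containing an absolutely irreducible representation has finitely many irreducible objects, all absolutely irreducible.
\item The centre of such a block is a complete Noetherian local $\cO$-algebra with residue field~$k$. The endomorphism ring of the injective envelope of the sum of its irreducible objects is a finite module over the centre.
\item Injective objects of~$\cL$ are injective in $\Sm(G_0)$, and are divisible.
\end{enumerate}
\end{thm}

\section{Finiteness of torus cohomology}
\subsection{Irreducible representations}

\begin{prop}\label{prop:irreducible}
If $\tau_1,\dots,\tau_d\in\Sm_k(G_0)$ are absolutely irreducible, then the groups $H^i(\Delta,\tau_1\otimes\dots\otimes\tau_d)$ are finite.
\end{prop}
\begin{proof}
By the K\"unneth formula we may take $d=1$. We extend scalars to~$\Fpbar$ and prove finite-dimensionality. This is clear for characters, so it is enough to treat $\tau=\tau(\sigma,\lambda)$. Put $\gamma=a(1+p)$, $t=a(p)$ and $\Delta'=\langle\gamma,t\rangle$. As $\Delta$ has finite index in~$\Delta'$, Shapiro's lemma reduces us to the groups $H^i(\Delta',\tau\otimes\nu)$, for $\nu$ a character of~$\Delta'$. These vanish if $\nu(\gamma)\ne1$, because $\gamma$ is locally unipotent on~$\tau$. So suppose that $\nu(\gamma)=1$. We must show that $T-\lambda$ has finite-dimensional kernel and cokernel on each $H^i(\Delta',\cInd\sigma\otimes\nu)$.

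The group $\langle t\rangle$ acts freely on the vertices, with representatives $\Zp$ and $u+p^n\Zp$ for $n\ge1$ and $u\in(\Z/p^n)^\times$. Hence $t-1$ is injective on $\cInd\sigma\otimes\nu$, with cokernel $\bigoplus_{n\ge0}S_n$, where
\[
 S_0=\sigma_{\Zp},\qquad S_n=\bigoplus_{u\in(\Z/p^n)^\times}\sigma_{u+p^n\Zp}\quad(n\ge1).
\]
The groups in question are therefore
\[
 H^1=\bigoplus_{n\ge0}\ker(\gamma-1\mid S_n),\qquad
 H^2=\bigoplus_{n\ge0}\coker(\gamma-1\mid S_n).
\]
The operator $T$ maps $S_0$ to $S_0\oplus S_1$. For $n\ge1$, its restriction to~$S_n$ is the sum of maps $T^+:S_n\to S_{n+1}$ and $T^-:S_n\to S_{n-1}$. A ball has $p$ maximal proper sub-balls, so by \S\ref{sec:recollections} the map $T^+:S_n\to S_{n+1}$ is injective and the map $T^-:S_{n+1}\to S_n$ is surjective, for each $n\ge1$.

For $n\ge1$, split $S_n$ into $p-1$ summands according to $u\bmod p$. These two maps respect the splitting. In each summand $\gamma$ permutes the $p^{n-1}$ balls cyclically. The element $\gamma^{p^{n-1}}$ fixes each ball and permutes its maximal sub-balls cyclically. So it acts on $\sigma_{u+p^n\Zp}$ through a non-trivial unipotent element of $\PGL_2(\Fp)$, and thus with a single Jordan block. It follows that $\gamma$ acts on each summand with a single Jordan block, of size $p^{n-1}\dim\sigma$. Consequently, between $S_n$ and $S_{n+1}$ with $n\ge1$,
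\begin{itemize}
\item $T^+$ is bijective on the kernels of $\gamma-1$, and zero on the cokernels;
\item $T^-$ is bijective on the cokernels of $\gamma-1$.
\end{itemize}

On $H^1$, looking at the component of largest index shows that the kernel of $T-\lambda$ lies in the term $n=0$, and that the cokernel is spanned by the terms $n\le1$. In~$H^2$ the terms $n\le1$ form a finite-dimensional $T$-stable subspace. On the quotient, $T$ is surjective and locally nilpotent, with kernel of dimension $p-1$. So on this quotient $T-\lambda$ is bijective if $\lambda\ne0$, and surjective with finite-dimensional kernel if $\lambda=0$.
\end{proof}

\subsection{The action of the centre on a complex}
Theorem~\ref{thm:paskunas} gives operators on the cohomology groups of an admissible complex. We need them to act on the complex itself.

\begin{prop}\label{prop:centre}
Let $C$ be an admissible complex. After enlarging~$E$, there are a full abelian subcategory $\cA\subset\Sm(G)$, closed under subquotients, and elements $x_1,\dots,x_s$ of the centre of~$\cA$, with the following properties.
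\begin{enumerate}
\item Each $x_i$ is locally nilpotent on every object of~$\cA$.
\item An admissible object of~$\cA$ killed by all the~$x_i$ has finite length, and its constituents are as in Proposition~\ref{prop:irreducible}.
\item The functor $D^b(\cA)\to D^b(\Sm(G))$ is fully faithful, and $C$ lies in its essential image.
\end{enumerate}
\end{prop}
\begin{proof}
Put $M=\bigoplus_iH^i(C)$. As a representation of any one factor of~$G$, it is a union of admissible subrepresentations, so it lies in~$\cL$. Its block components are $G$-stable, so each non-zero one meets the finite set $M^K[\varpi]\setminus\{0\}$. Enlarge~$E$ so that, for each factor, the subrepresentation generated by $M^K[\varpi]$ has absolutely irreducible constituents. Let $\cA_0$ be the product of the finitely many blocks containing these constituents. Let $\cA$ consist of the objects of $\Sm(G)$ whose restriction to every factor lies in~$\cA_0$. Then $M\in\cA$.

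If $w$ is an element of an object of~$\cA$, then $\cO[G]w$ is a quotient of the tensor product of the $d$ representations generated by~$w$ under the separate factors. So it has finite length, and its constituents have the form $\tau_1\otimes\dots\otimes\tau_d$ with $\tau_i\in\cA_0$ irreducible.

Let $\gr$ be the Jacobson radical of the centre of~$\cA_0$. An element of~$\gr$, acting through one factor of~$G$, defines an element of the centre of~$\cA$. Let $x_1,\dots,x_s$ be the elements obtained in this way from the $d$ factors and from a finite set of generators of~$\gr$. They kill the irreducible objects, which proves~(1).

Let $J_0$ be the injective envelope in~$\cA_0$ of the sum of its irreducible objects. It is divisible, so $J_0=P\otimes E/\cO$ with $P=\varprojlim J_0[\varpi^n]$ torsion-free. Put $J=P^{\otimes d}\otimes E/\cO$. This is a divisible object of~$\cA$ with $J[\varpi]=J_0[\varpi]^{\otimes d}$, and it contains every irreducible object of~$\cA$. We claim that if $I$ is any direct sum of copies of~$J$, then
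\begin{equation}\label{eq:ext}
 \Ext^i_{\Sm(G)}(N,I)=0\qquad\text{for all }N\in\cA\text{ and }i>0.
\end{equation}

By transfinite induction on a composition series, we may assume that $N$ is irreducible. Both $I$ and the injective objects of $\Sm(G)$ are divisible, so the group in~\eqref{eq:ext} equals $\Ext^i_{\Sm_k(G)}(N,I[\varpi])$. We show by induction on~$d$, starting from the trivial case $d=0$, that this vanishes for any direct sum $I[\varpi]$ of copies of $J_0[\varpi]^{\otimes d}$. Write $G=G_0\times G'$ and $N=\tau\otimes N'$. The functor
\[
 \Hom_{G_0}(\tau,-):\Sm_k(G)\to\Sm_k(G')
\]
has an exact left adjoint, so it preserves injectives. An injective object~$W$ of $\Sm_k(G)$ is the filtered union of the~$W^{K'}$, for $K'\subset G'$ compact open, and these are injective in $\Sm_k(G_0)$, again by adjunction. By Lemma~\ref{lem:colimits}, the derived functors of $\Hom_{G_0}(\tau,-)$ are therefore the $\Ext^b_{\Sm_k(G_0)}(\tau,-)$. We obtain a spectral sequence
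\[
 \Ext^a_{\Sm_k(G')}\bigl(N',\Ext^b_{\Sm_k(G_0)}(\tau,I[\varpi])\bigr)\Rightarrow\Ext^{a+b}_{\Sm_k(G)}(N,I[\varpi]).
\]
A direct sum of copies of~$J_0$ is injective in the locally finite category~$\cL$, hence in $\Sm(G_0)$ by Theorem~\ref{thm:paskunas}(3). So $I[\varpi]$ is injective in $\Sm_k(G_0)$, and the terms with $b>0$ vanish. As $\Hom_{G_0}(\tau,I[\varpi])$ is a direct sum of copies of $J_0[\varpi]^{\otimes(d-1)}$, the claim follows by induction.

By~\eqref{eq:ext}, each such $I$ is injective in~$\cA$. Every object of~$\cA$ is an essential extension of its socle, so it embeds in such an~$I$, and has a resolution by them. Hence $\Ext$ groups between objects of~$\cA$ are the same in~$\cA$ and in $\Sm(G)$. This gives~(3), by induction on the number of non-zero cohomology groups.

Finally, the socle of an admissible object has finite length, so the object embeds in some~$J^{\oplus n}$. If it is killed by the~$x_i$, it lands in $(J_0[\gr]^{\otimes d})^{\oplus n}$. The functor $\Hom(-,J_0)$ is exact and faithful on~$\cA_0$. It sends $J_0[\gr]$ to $\End(J_0)/\gr\End(J_0)$, which is finite by Theorem~\ref{thm:paskunas}(2). So $J_0[\gr]$ has finite length, and (2) follows.
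\end{proof}

\subsection{Periods}
The next definition describes integration over a $q$-dimensional cycle which is stable under the torus.

\begin{defn}\label{defn:period}
Let $C$ be an admissible complex. An element $e\in H^q(\Gamma,C)^\vee$ is a \emph{period} if there is a $\Delta$-equivariant map from~$C$ to a bounded below complex~$D$ of $\cO[\Delta]$-modules such that $H^i(\Delta_0,D)=0$ for $i>q$, and $e$ is the pullback of a $\Delta$-invariant element of $H^q(\Delta_0,D)^\vee$.
\end{defn}

\begin{thm}\label{thm:periods}
Let $C$ be an admissible complex. After enlarging~$E$, there is an $\cO$-algebra homomorphism from a ring $R=\cO[[x_1,\dots,x_s]]$ to the centre of $\End_{D^b(\Sm(G))}(C)$ such that, for each~$q$, the periods lie in a finitely generated $R$-submodule of $H^q(\Gamma,C)^\vee$.

In particular, every set of periods in $H^q(\Gamma,C)^\vee$ has a finite subset which generates the same $R$-module.
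\end{thm}
\begin{proof}
Apply Proposition~\ref{prop:centre}, and represent $C$ by a bounded complex~$C_0$ in~$\cA$. By~(1), the ring~$R$ acts on~$C_0$, and each element is killed by a power of the maximal ideal. By~(3), this action commutes with all endomorphisms of~$C$ in the derived category.

We first show that the modules $H^i(\Delta,C)^\vee$ are finitely generated over~$R$. For $1\le j\le s$, let $C_j$ be the mapping fibre of $x_j:C_{j-1}\to C_{j-1}$. Thus $C_s$ is a Koszul complex. Its cohomology is admissible and killed by every~$x_j$. By Propositions~\ref{prop:centre}(2) and~\ref{prop:irreducible}, the groups $H^i(\Delta,C_s)$ are finite. The long exact sequences give injections
\[
 H^i(\Delta,C_{j-1})^\vee/x_j\hookrightarrow H^i(\Delta,C_j)^\vee .
\]
By descending induction on~$j$ and the topological Nakayama lemma, all the compact $R$-modules $H^i(\Delta,C_j)^\vee$ are finitely generated.

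The Koszul complex of~$\Delta$ is obtained from that of~$\Delta_0$ by forming the Koszul complex of the $d$ operators $t_v-1$. The inclusion of the term of top degree gives a map
\[
 H^q(\Delta_0,D)\to H^{q+d}(\Delta,D),
\]
natural in the complex~$D$. If $H^i(\Delta_0,D)=0$ for $i>q$, the Hochschild--Serre spectral sequence shows that this map identifies its target with the $\Delta$-coinvariants of its source. By naturality, every period lies in the image of the $R$-linear map $H^{q+d}(\Delta,C)^\vee\to H^q(\Gamma,C)^\vee$.
\end{proof}

\section{Twisted central values}
\subsection{Modular symbols}\label{sec:symbols}
Fix an isomorphism $\CC\cong\Qpbar$, and suppose that $E$ contains the $m$th roots of unity. Let $S$ be a finite set of places containing those dividing $\gn p\infty$ and the different, and at least one finite place prime to~$p$. Fix a character $\eta$ of $\prod_{v\in S}F_v^\times$ with $\eta^m=1$. Let $\cX_\eta$ be the set of Hecke characters~$\chi$ with $\chi^m=1$ and $\chi_v=\eta_v$ for all $v\in S$.

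Let $v$ be a finite place with uniformizer~$\varpi_v$, and let $\mu$ be a finite order character of~$F_v^\times$ with conductor exponent~$c$. Put $n_\mu=n(\varpi_v^{-c})$ if $c>0$, and $n_\mu=1$ otherwise. For $\pi\in\Pi(\gn)$, let $W_v$ be the newvector in the Whittaker model of~$\pi_v$ for the standard additive character. The local zeta integral
\begin{equation}\label{eq:local}
 \int_{F_v^\times}W_v(a(y)n_\mu)\,\mu(y)\,d^\times y
\end{equation}
is non-zero. Indeed, it is a non-zero multiple of $L(\half,\pi_v\otimes\mu)$ if $c=0$, and of a Gauss sum if $c>0$. If $v\notin S$ and $W_v(1)=1$, it equals $L(\half,\pi_v\otimes\mu)$ times a non-zero constant which is independent of~$\pi$, and which is~$1$ when $c=0$.

Choose a compact open subgroup $K^p=\prod_{v\nmid p\infty}K_v$ as follows. For $v\notin S$ take $K_v=\PGL_2(\cO_{F_v})$. For $v\in S$ take $K_v$ to be torsion-free and contained in $n_{\eta_v}K_0(\gn)_vn_{\eta_v}^{-1}$. Let $K_\infty^\circ$ be the standard maximal connected compact subgroup at infinity. For $K=K^pK_p$ with $K_p\subset G$ compact open, put
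\[
 X_K=\PGL_2(F)\backslash\PGL_2(\A)/K_\infty^\circ K,\qquad
 C=\varinjlim_{K_p,\,n}C_c^\bullet(X_K,\varpi^{-n}\cO/\cO),
\]
where $C^\bullet_c$ denotes singular cochains with compact support. This is a complex in $\Sm(G)$, on which the Hecke operators $T_v$, $v\notin S$, act. If $K_p'$ is an open normal subgroup of~$K_p$, then $K_p/K_p'$ acts freely on $X_{K^pK_p'}$. So for each finite free $\cO$-module~$\Lambda$ with a continuous action of~$K_p$ we have
\begin{equation}\label{eq:finite-level}
 H^i(K_p,C\otimes\Lambda)=H^i_c(X_K,\Lambda\otimes E/\cO).
\end{equation}
By Lemma~\ref{lem:admissible}, $C$ is admissible. Let $R$ be as in Theorem~\ref{thm:periods}.

Let $q$ be the number of infinite places of~$F$, and let $U_\infty$ be the maximal connected compact subgroup of~$F_\infty^\times$. We use the map~$a$ to view $\Gamma$ and~$\Delta$ inside $(F\otimes\Qp)^\times$. Given $\chi\in\cX_\eta$, put $n_\chi=\prod_{v\notin S}n_{\chi_v}$. Choose a compact open subgroup~$U^p$ of the prime-to-$p$ finite ideles such that $\chi(U^p)=1$ and $n_\chi^{-1}a(U^p)n_\chi\subset K^p$. For $U_p\subset\Gamma$ open, let
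\[
 Y_{U_p}=F^\times\backslash\A^\times/U_\infty U^pU_p .
\]
This is an abelian Lie group of dimension~$q$ with finitely many components, and $\Gamma/U_p$ acts freely on it. When $U_p\subset K_p$, there is a proper map
\[
 j:Y_{U_p}\to X_K,\qquad y\mapsto a(y)n_\chi .
\]
These maps give a $\Delta$-equivariant map from $C$ to $D=\varinjlim C_c^\bullet(Y_{U_p},\varpi^{-n}\cO/\cO)$, and $H^i(\Gamma,D)=H^i_c(Y_\Gamma,E/\cO)$ vanishes for $i>q$.

Give $Y_\Gamma$ a translation-invariant orientation. Since $\chi^m=1$, the character~$\chi$ is trivial on $\Gamma$ and~$\Delta$. So it is a $\Delta$-invariant locally constant function on~$Y_\Gamma$, and
\[
 e_\chi:H^q(\Gamma,C)\to E/\cO,\qquad c\mapsto\int_{Y_\Gamma}\chi\cdot j^*c
\]
is a period in the sense of Definition~\ref{defn:period}.

\begin{prop}\label{prop:interpolation}
There are characters $\chi_1,\dots,\chi_n\in\cX_\eta$, and for each $\chi\in\cX_\eta$ a constant $g(\chi)\ne0$ and power series $P_{\chi,1},\dots,P_{\chi,n}\in R$, with the following property. For each $\pi\in\Pi(\gn)$ there is a point $x_\pi$ of the open unit polydisc in~$\Qpbar^{\,s}$ such that the numbers $\ell_\pi(\chi)=g(\chi)L(\half,\pi\otimes\chi)$ satisfy
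\[
 \ell_\pi(\chi)=\sum_{i=1}^nP_{\chi,i}(x_\pi)\,\ell_\pi(\chi_i)\qquad\text{for all }\chi\in\cX_\eta .
\]
\end{prop}
\begin{proof}
By Theorem~\ref{thm:periods}, we can choose the $\chi_i$ and $P_{\chi,i}$ so that
\begin{equation}\label{eq:relation}
 e_\chi=\sum_{i=1}^nP_{\chi,i}\,e_{\chi_i}.
\end{equation}

Fix $\pi$, and let $V$ be its weight. As $p$ splits completely, we may view $V$ as an algebraic representation of~$G$ over~$E$. It has a non-zero linear form~$\beta$ which is invariant under the diagonal torus. The vectors $n_{\eta_v}W_v$, $v|p$, are fixed by~$\Gamma$, because $\eta$ is trivial on~$\Gamma$. Choose a compact open subgroup $K_p\supset\Gamma$ which fixes them, and a $K_p$-stable lattice $\Lambda\subset V$ with $\beta(\Lambda)\subset\cO$. Restriction to~$\Gamma$, followed by~$\beta$, gives a map
\[
 H^q(K_p,C\otimes\Lambda)\to H^q(\Gamma,C).
\]
It is natural in the object~$C$ of the derived category, so it is $R$-linear. By~\eqref{eq:finite-level}, the space $H^q(K_p,C\otimes\Lambda)^\vee\otimes E$ is dual to $H^q_c(X_K,V)$. We obtain an action of~$R$ on $H^q_c(X_K,V)$ commuting with the~$T_v$, and an $R$-balanced pairing of this space with $H^q(\Gamma,C)^\vee$, for which
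\[
 \langle c,e_\chi\rangle=\int_{Y_\Gamma}\chi\cdot\beta(j^*c).
\]
Here the local system~$V$ is defined using the action of~$K_p$. It is identified with the one defined using the action of $\PGL_2(F)$ by letting the $p$-component of an adelic point act. On the image of~$j$ this component is diagonal, so the identification does not change~$\beta$. We can therefore compute the integral over~$\CC$.

Let $H_\pi\subset H^q_c(X_K,V)\otimes\Qpbar$ be the subspace on which the~$T_v$ act by the Hecke eigenvalues of~$\pi$. It is stable under~$R$. It consists of the cuspidal classes of~$\pi$, and is isomorphic to $H^q(\mathfrak g,K_\infty^\circ;\pi_\infty\otimes V)\otimes\pi_f^K$; see~\cite{Har}. For $c\in H_\pi$, the integral is a sum of Hecke integrals $\int_{F^\times\backslash\A^\times}\varphi(a(y)n_\chi)\chi(y)\,d^\times y$ with $\varphi\in\pi$, divided by the volume of $U^p\Gamma$. These factor into local integrals. The factors at $v\notin S$ are given by~\eqref{eq:local}. The factors at $v\in S$, and the Euler factors there, depend on~$\chi$ only through~$\eta$. Hence
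\begin{equation}\label{eq:birch}
 \langle c,e_\chi\rangle=\Omega(c)\,g(\chi)\,L(\half,\pi\otimes\chi),
\end{equation}
where $\Omega$ is a linear form on~$H_\pi$ independent of~$\chi$, and $g(\chi)\ne0$ is independent of~$\pi$. The form~$\Omega$ is non-zero. At the finite places of~$S$ this follows from~\eqref{eq:local} and our choice of~$K$. At the infinite places it is the non-vanishing of the archimedean modular symbol for $\GL_2\times\GL_1$; see~\cite{Hid} or~\cite{Sun}.

Let $H'$ be the largest $R$-stable subspace of $\ker\Omega$. Choose $c\in H_\pi$ whose image in $H_\pi/H'\ne0$ is a non-zero eigenvector for~$R$. Then $\Omega(c)\ne0$, by the maximality of~$H'$. The ring~$R$ acts through a finite $\cO$-algebra, so the eigenvalues are given by evaluation at a point~$x_\pi$ of the open unit polydisc. Thus $\Omega(Pc)=P(x_\pi)\Omega(c)$ for all $P\in R$. Now pair~\eqref{eq:relation} with~$c$, apply~\eqref{eq:birch}, and divide by~$\Omega(c)$.
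\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $r\ge1$, and let $\cX$ be a set of Hecke characters~$\chi$ with $\chi^m=1$. There is a finite subset $\cX_0\subset\cX$ such that, for any $\pi_1,\dots,\pi_r\in\Pi(\gn)$, the functions $\chi\mapsto L(\half,\pi_i\otimes\chi)$ satisfy the same linear relations on~$\cX_0$ as on~$\cX$.
\end{thm}
\begin{proof}
There are finitely many possibilities for~$\eta$, so we may assume that $\cX\subset\cX_\eta$. We may also replace $L(\half,\pi\otimes\chi)$ by $\ell_\pi(\chi)$. Let $1\le h\le r$, and let $R_h$ be the power series ring over~$\cO$ in $h$ sets $x^{(1)},\dots,x^{(h)}$ of $s$ variables. For $\psi=(\psi_1,\dots,\psi_h)\in\cX^h$ and $\mathbf i\in\{1,\dots,n\}^h$, put
\[
 Q_{\psi,\mathbf i}=\det\bigl(P_{\psi_b,i_a}(x^{(a)})\bigr)_{1\le a,b\le h}\in R_h .
\]
By Proposition~\ref{prop:interpolation} and multilinearity, for any $\pi_1,\dots,\pi_h\in\Pi(\gn)$ we have
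\begin{equation}\label{eq:minor}
 \det\bigl(\ell_{\pi_a}(\psi_b)\bigr)_{a,b}
 =\sum_{\mathbf i}Q_{\psi,\mathbf i}(x_{\pi_1},\dots,x_{\pi_h})\prod_{a=1}^h\ell_{\pi_a}(\chi_{i_a}).
\end{equation}
Since $R_h$ is Noetherian, the submodule of $R_h^{\oplus n^h}$ spanned by the vectors $(Q_{\psi,\mathbf i})_{\mathbf i}$ is spanned by finitely many of them. If~\eqref{eq:minor} vanishes for these finitely many~$\psi$, it vanishes for all $\psi\in\cX^h$.

Let $\cX_0$ be the set of characters occurring in the chosen tuples, for $1\le h\le r$. Then the matrix $(\ell_{\pi_a}(\chi))$, with rows $1\le a\le r$, has the same rank whether $\chi$ runs over~$\cX_0$ or over~$\cX$. So its rows satisfy the same relations in the two cases.
\end{proof}

We will use the following form of \cite[Thm.~B]{FH}. Consider the quadratic characters with prescribed components at a finite set of places, which includes the infinite places and those where $\pi$ ramifies. The root number of $\pi\otimes\chi$ is constant on this family. If it is~$+1$, then $L(\half,\pi\otimes\chi)\ne0$ for infinitely many members. If it is~$-1$, then $L(s,\pi\otimes\chi)$ has a simple zero at $s=\half$ for infinitely many members. Moreover, if $\pi\in\Pi(\gn)$ and $\chi_v=1$ at all finite places where $\pi$ ramifies, then
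\begin{equation}\label{eq:sign}
 \varepsilon(\half,\pi\otimes\chi)=\varepsilon(\half,\pi)\prod_{v|\infty}\chi_v(-1).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:determination}]
Apply Theorem~\ref{thm:main} with $m=r=2$ to the set of all characters with $\chi^2=1$. The given identity then holds for every such~$\chi$. By~\cite{FH} its left side is not identically zero, so $\kappa\ne0$. Two cuspidal representations of $\PGL_2(\A)$ whose quadratic twists have proportional central values, not all zero, are isomorphic by \cite[Thm.~1.1]{Li}.
\end{proof}

\section{Twists of analytic rank one}
\subsection{Heegner divisors}
From now on $F$ is totally real of odd degree, and $m=1$. Take $S$ and~$K^p$ as in \S\ref{sec:symbols}, with $\eta=1$. Let $B$ be a quaternion algebra over~$F$ which is split at all finite places and at exactly one real place. We now write $X_K/F$ for the Shimura curve of the group $B^\times/F^\times$ of level $K\subset\PGL_2(\A_f)$, and $J_K$ for the Jacobian of its smooth compactification.

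Let $\pi\in\Pi(\gn)$ have parallel weight two and Hecke field $\Q(\pi)$. Choose $K=K^pK_p$ with $K_p=K_0(p^n)_p$ and $n$ large, so that $K$ fixes the newvector of~$\pi$ and contains~$\Gamma$. The Hecke eigenvalues of~$\pi$ define a maximal ideal of $\Q[T_v:v\notin S]$, and a subscript~$\pi$ will denote the primary component at this ideal. The corresponding factor of~$J_K$ is isogenous to a power of a simple abelian variety~$A_\pi$, of dimension $[\Q(\pi):\Q]$, and $\varinjlim_{K'}\Hom(J_{K'},A_\pi)\otimes\Q$ is a model of~$\pi_f$ over~$\Q(\pi)$ \cite[\S3.2]{YZZ}. This maximal ideal does not occur in the functions on the geometric components or the cusps of~$X_K$. So a divisor~$Z$ defined over an extension $H/F$ has a component $Z_\pi\in(J_K(H)\otimes\Q)_\pi$.

Let $\chi_1,\chi_2$ be non-trivial quadratic characters, both trivial at the finite places of~$S$, with $\chi_1$ trivial and $\chi_2$ non-trivial at every real place. Then $\chi_1\chi_2$ cuts out a CM extension $F'/F$ in which the finite places of~$S$ split. Fix an embedding $F'\subset B$. Let $\mathbf T=F'^\times/F^\times$ be the resulting torus over~$F$, and let $z$ be its fixed point in the upper half plane. The character $\xi=\chi_1\circ\mathrm{N}_{F'/F}$ of $\mathbf T(F)\backslash\mathbf T(\A_f)$ is trivial at the places above~$p$. It corresponds to $H/F'$, where $H$ is the field cut out by $\chi_1$ and~$\chi_2$.

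\begin{defn}
A \emph{Heegner datum} is a triple $\gd=(\chi_1,\chi_2,g)$, with $\chi_1,\chi_2$ as above and $g\in\PGL_2(\A_f)$, such that $g_p^{-1}\mathbf T(F\otimes\Qp)g_p$ is the diagonal torus of~$G$.
\end{defn}

Given $\gd$, we use $g_p$ to view $\Gamma$ and~$\Delta$ inside $\mathbf T(F\otimes\Qp)$. Let $U^p$ be the kernel of~$\xi$ on $\mathbf T(\A_f^p)\cap gK^pg^{-1}$. For $U_p\subset\Gamma$ open, put
\[
 Y_{U_p}=\mathbf T(F)\backslash\mathbf T(\A_f)/U^pU_p .
\]
The group $\Gamma/U_p$ acts freely on this finite set, since $\mathbf T(F)\cap U^p\Gamma$ is finite and torsion-free. The reciprocity map of~$F'$ makes $Y_{U_p}$ into a finite \'etale $F'$-scheme. For $U_p\subset K_p$ the map $j:Y_{U_p}\to X_K$, $y\mapsto[z,yg]$, is then defined over~$F'$. Set
\[
 Z_\gd=\sum_{y\in Y_\Gamma}\xi(y)\,j(y).
\]
This divisor on~$X_K$ is defined over~$H$, and $\Gal(H/F')$ acts on it by~$\xi$.

\begin{prop}\label{prop:gross-zagier}
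Fix $\chi_1$ and~$\chi_2$. The function $L(s,\pi\otimes\chi_1)L(s,\pi\otimes\chi_2)$ has a simple zero at $s=\half$ if and only if $(Z_\gd)_\pi\ne0$ for some Heegner datum $\gd=(\chi_1,\chi_2,g)$.
\end{prop}
\begin{proof}
The function is $L(s,\pi_{F'}\otimes\xi)$, and its sign is~$-1$ by~\eqref{eq:sign}. Averaging over CM points against~$\xi$ gives a $(\mathbf T(\A_f),\xi)$-equivariant map~$\mathcal P$ from the above model of~$\pi_f$ to $A_\pi(H)\otimes\Q$. For $\varphi\in\Hom(J_K,A_\pi)\otimes\Q$, the point $\mathcal P(g\varphi)$ is a non-zero rational multiple of $\varphi((Z_\gd)_\pi)$. At each finite place, either $F'$ splits or $\pi_v$ is an unramified principal series, so $\Hom_{\mathbf T(F_v)}(\pi_v,\xi_v)\ne0$. Under this condition, the Gross--Zagier formula of \cite[Thm.~1.2]{YZZ} says that $\mathcal P\ne0$ if and only if $L'(\half,\pi_{F'}\otimes\xi)\ne0$.

If $(Z_\gd)_\pi\ne0$, then some~$\varphi$ does not kill it, so $\mathcal P\ne0$. Conversely, suppose that $\mathcal P\ne0$, and let $\varphi$ be the newvector. For $v|p$, the linear form on~$\pi_v$ invariant under the diagonal torus is unique up to a scalar, and is non-zero on the newvector by~\eqref{eq:local}. Away from~$p$, the translates of the newvector span the representation. So for any permitted~$g_p$ there is a~$g^p$ with $\mathcal P(g\varphi)\ne0$.
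\end{proof}

As $\gd$ varies, these divisors are defined over infinitely many different number fields. However, $p$ splits completely in all of them. We fix an embedding $\overline F\to\Qpbar$ and regard everything as defined over~$\Qp$.

\begin{prop}\label{prop:heegner-period}
There are an admissible complex~$C$ with an action of the~$T_v$, and a period $e_\gd\in H^2(\Gamma,C)^\vee$ for each Heegner datum~$\gd$, with the following property. For all $\pi$ and~$K$ as above, the image of~$e_\gd$ in $(H^2(K_p,C)^\vee\otimes E)_\pi$ is non-zero if and only if $(Z_\gd)_\pi\ne0$.
\end{prop}
\begin{proof}
Let $C$ be the direct limit, over all $K_p$ and~$n$, of the global sections of the Godement resolution of $\cO\otimes\mu_{p^n}$ on the \'etale site of $X_{K,\Qp}$. Since the transition maps are finite \'etale, with free action of the covering groups,
\[
 H^i(K_p,C)=H^i(X_{K,\Qp},E/\cO(1)).
\]
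These groups are cofinitely generated and vanish for $i>4$, so $C$ is admissible by Lemma~\ref{lem:admissible}. The same construction for the schemes $Y_{U_p,\Qp}$ gives a complex~$D$ and a $\Delta$-equivariant map $j^*:C\to D$. The group $H^i(\Gamma,D)=H^i(Y_{\Gamma,\Qp},E/\cO(1))$ is a sum of Galois cohomology groups of $p$-adic fields, so it vanishes for $i>2$.

Since $\xi$ is trivial at the places above~$p$, it defines a $\Delta$-invariant function on the closed points~$y$ of $Y_{\Gamma,\Qp}$. Using the invariant maps of local class field theory, we obtain a period
\[
 e_\gd(c)=\sum_y\xi(y)\operatorname{inv}_y(j^*c).
\]

By Poincar\'e duality and local Tate duality, $H^2(K_p,C)^\vee\otimes E=H^2_c(X_{K,\Qp},E(1))$, and the image of~$e_\gd$ in this space is the cycle class of~$Z_\gd$. Only the first cohomology of the compactified curve over~$\Qpbar$ contributes to the $\pi$-component. So the Hochschild--Serre spectral sequence identifies that component with $H^1(\Qp,V_pJ_K)_\pi\otimes E$. It identifies the $\pi$-component of the cycle class, up to sign, with the Kummer class of $(Z_\gd)_\pi$. The proposition follows, because both of the maps
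\[
 J_K(H)\otimes\Q\to J_K(\Qp)\otimes\Q\to H^1(\Qp,V_pJ_K)
\]
are injective.
\end{proof}

\subsection{The rank one theorem}

\begin{thm}\label{thm:rank-one}
There is a finite set of pairs $(\chi_1,\chi_2)$ of non-trivial quadratic characters, trivial at the places dividing~$\gn p$, such that every $\pi\in\Pi(\gn)$ of parallel weight two satisfies the following for at least one pair.
\begin{enumerate}
\item The function $L(s,\pi\otimes\chi_1)L(s,\pi\otimes\chi_2)$ has a simple zero at $s=\half$.
\item One of $\chi_1,\chi_2$ occurs in the Galois module $A_\pi(\overline F)\otimes\Q$.
\end{enumerate}
\end{thm}
\begin{proof}
Apply Theorem~\ref{thm:periods} to the complex of Proposition~\ref{prop:heegner-period}. We obtain Heegner data $\gd_1,\dots,\gd_n$ such that every~$e_\gd$ is an $R$-linear combination of the~$e_{\gd_i}$. We take the pairs underlying these data.

Fix $\pi$. As $[F:\Q]$ is odd, \eqref{eq:sign} shows that the permitted twists $\pi\otimes\chi_1$ and $\pi\otimes\chi_2$ have opposite root numbers. By~\cite{FH}, we can choose $\chi_1$ and~$\chi_2$ so that one twist has a non-zero central value and the other has a simple central zero. By Propositions~\ref{prop:gross-zagier} and~\ref{prop:heegner-period}, some~$e_\gd$ has non-zero image in $(H^2(K_p,C)^\vee\otimes E)_\pi$. The map to this space is $R$-linear, because $R$ commutes with the Hecke operators. So some $e_{\gd_i}$ has non-zero image, and $(Z_{\gd_i})_\pi\ne0$.

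Proposition~\ref{prop:gross-zagier} now gives~(1) for the pair underlying~$\gd_i$. A suitable map $J_K\to A_\pi$ sends $(Z_{\gd_i})_\pi$ to a non-zero element of $A_\pi(H)\otimes\Q$ on which $\Gal(H/F')$ acts by~$\xi$. The characters of $\Gal(H/F)$ extending~$\xi$ are $\chi_1$ and~$\chi_2$, which gives~(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:jacobians}]
Every quotient of $J_0(Np^n)$ is isogenous to a product of varieties~$A_\pi$ with $\pi\in\Pi(N\Z)$ of weight two, so it is enough to treat these. Apply Theorem~\ref{thm:rank-one} $r$ times with $F=\Q$. Start with $\gn=N\Z$, and at each step multiply~$\gn$ by the conductors of the characters found so far. The characters found at different steps are then distinct. Let $H$ be the field cut out by all of them. For each~$\pi$, at least $r$ distinct characters of $\Gal(H/\Q)$ occur in $A_\pi(H)\otimes\Q$. Each eigenspace is a vector space over $\Q(\pi)$, so $\rank A_\pi(H)\ge r[\Q(\pi):\Q]=r\dim A_\pi$.
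\end{proof}

\end{document}
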